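# Certifying sparse principal components near the minimax rate is at least as hard as learning juntas

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n$ standard Gaussian vectors in $\mathbf R^p$, the $k$-sparse largest eigenvalue of the empirical covariance matrix exceeds one by about $\sqrt{k\log p/n}$. We ask whether an efficiently computable upper bound can come close to this value. We show that a polynomial-time bound within a factor $\min(k,\log p)^{o(1)}$ of it would allow functions of $t$ out of $N$ Boolean variables to be learned in time $O_t(N^A)$, with $A$ independent of $t$. If no such learning algorithm exists, every polynomial-time relaxation of sparse PCA loses a power of $\min(k,\log p)$ on Gaussian data. The proof makes no assumption about planted cliques. It amplifies a hidden parity, whose effect on the sparse eigenvalue is slight, by splitting the rows of a random matrix recursively.

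*Keywords:* sparse principal component analysis, certification, juntas, sparse parities, restricted isometry.

## 1. Introduction

Berthet and Rigollet (2013a) showed that a $k$-sparse principal component of strength $\theta$ can be detected once $\theta\gtrsim\sqrt{k\log p/n}$, by thresholding the sparse eigenvalue $\lambda^k_{\max}(\hat\Sigma)$. This statistic is NP-hard to compute, and the relaxations that they analyze lose a factor $\sqrt k$. A relaxation is an efficiently computable upper bound $\varphi\ge\lambda^k_{\max}$, and its quality is determined by its size under the null hypothesis. They therefore asked for which $\alpha\in[1,2]$ one can have, with high probability under the null,
$$\varphi(\hat\Sigma)\le 1+C\sqrt{k^\alpha\log p/n}.\tag{$B_\alpha$}$$
They observed that the available worst-case results did not answer this question. Those results left room for an approximation within a large constant factor, and they said nothing about Gaussian inputs. They then showed that $(B_\alpha)$ with $\alpha<2$ for their semidefinite relaxation would give a new algorithm for the planted clique problem.

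The planted clique hypothesis has been the basis of the subject ever since. It yields lower bounds for all efficient tests [Berthet and Rigollet (2013b), Gao, Ma and Zhou (2017), Brennan and Bresler (2019)]. It also yields lower bounds for certifying the restricted isometry property [Koiran and Zouzias (2014), Wang, Berthet and Plan (2016)] and for approximating sparse norms [Tang, Han and Zhang (2026)]. Ding, Kunisky, Wein and Bandeira (2021) give evidence from low-degree polynomials. On worst-case inputs, some constant gaps are NP-hard [Chan, Papailiopoulos and Rubinstein (2016), Weed (2018)], and all constant gaps are hard under the Small Set Expansion hypothesis [Natarajan and Wu (2014), Chan et al. (2016)].

The planted clique hypothesis already asserts that a large dense block can be hidden in a random matrix, which is close to the desired conclusion. It is natural to ask whether the gap also follows from an assumption that concerns neither dense blocks nor a wide separation between two thresholds.

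We show that it does, in part. Our assumption is that functions of a fixed number $t$ of variables cannot be learned in polynomial time with an exponent independent of $t$. Under this assumption, for every polynomial running time there is $c>0$ such that no algorithm certifies
$$\lambda^k_{\max}(\hat\Sigma)\le1+\min(k,\log p)^{c}\sqrt{k\log p/n}$$
on Gaussian data. This holds whenever $n$ and $p$ are polynomially related and $k\le p^{1-\Omega(1)}$ tends to infinity. In particular, $(B_1)$ fails for every efficient relaxation and every constant $C$. When $k\le\log p$, $(B_\alpha)$ fails for some $\alpha>1$. To our knowledge, no unbounded gap on Gaussian inputs had been derived from the hardness of juntas or sparse parities.

A hidden parity among $t$ rows of a random binary matrix makes these rows equal to one together only slightly too often: they behave like $\kappa$ independent rows, for some $\kappa$ between $t-1$ and $t$. We show that this gain compounds. We replace *every* row by $t$ hidden rows tied by a parity, and repeat. After $L$ rounds, $t^L$ rows behave like $\kappa^L$ independent ones, while the number of rows has grown only by a factor $(2t)^L$.

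Several ingredients are borrowed. Applebaum, Barak and Wigderson (2010) hide sparse linear dependencies in a random matrix, and iterating a parity check is the product construction of Elias (1954). The analysis is a hybrid argument on a tree, in the style of Goldreich, Goldwasser and Micali (1986). Bandeira, Kunisky and Wein (2020) prove the hardness of certification by planting quietly.

The result falls short of a full explanation of the gap. The exponent $c$ depends on the running time and is far from the value $1/2$ that planted clique gives. The result concerns upper bounds on $\lambda^k_{\max}$, and not arbitrary tests in the spiked model. Finally, the assumption is still an average-case one.

Section 2 states the problem and Section 3 the assumption. Section 4 contains the amplification argument, and Section 5 the main theorem. Section 6 treats non-Gaussian entries and the restricted isometry property.

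**Notation.** We write $[N]=\{1,\dots,N\}$, and $|v|$ for the Euclidean norm. The set of unit vectors with at most $k$ nonzero entries is $\mathcal B_0(k)$. For $x\in\{\pm1\}^N$, let $\chi_S(x)=\prod_{i\in S}x_i$ and $\hat f(S)=\mathbb E[f(x)\chi_S(x)]$, with $x$ uniform. Logarithms are natural unless a base is shown. Subscripts in $O_t(\cdot)$ list the parameters on which the constant may depend.

## 2. Statement of the certification problem

For $X\in\mathbf R^{n\times p}$, let $\hat\Sigma=X^\top X/n$ and
$$\lambda^k_{\max}(\hat\Sigma)=\max_{v\in\mathcal B_0(k)}|Xv|^2/n .$$
Under $H_0$, the entries of $X$ are i.i.d. $\mathcal N(0,1)$. Lemma A.1(c) and a union bound over supports give, with probability at least $1-1/p$,
$$\lambda^k_{\max}(\hat\Sigma)\le\Big(1+3\sqrt{k\log p/n}\Big)^2.\tag{2.1}$$

Throughout, $a\in(0,1)$ is fixed. The integers $n$ and $k$ are functions of $p$, computable in time $O(p)$, such that
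$$p^a\le n\le p^{1/a},\qquad k\le p^{1-a},\qquad k\to\infty .\tag{2.2}$$
We write $r=\min(k,\log p)$ and $\delta=p^{-1/a}$.

**Definition 2.1.** A randomized algorithm $\psi$ with values in $\{0,1\}$ *certifies* $\lambda^k_{\max}\le\Lambda$ if, for all large $p$,
$$\mathbf P_{H_0}\big(\psi(X)=1\big)\ \ge\ \delta+\sup\Big\{\mathbf P\big(\psi(x)=1\big):\ \lambda^k_{\max}(x^\top x/n)>\Lambda\Big\}.$$

This requirement is weak. If $\varphi\ge\lambda^k_{\max}$ on all inputs and $\varphi(\hat\Sigma)\le\Lambda$ with probability at least $\delta$ under $H_0$, then $\psi=\mathbf 1\{\varphi\le\Lambda\}$ meets it. The definition thus covers every convex relaxation, even one that succeeds only with inverse polynomial probability.

We count arithmetic operations on real numbers, and draws from Gaussian or truncated Gaussian laws, at unit cost. See Ma and Wu (2015) for the discretization of such reductions.

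## 3. Link with learning theory

### 3.1. Juntas

A *$t$-junta* is a function $f:\{\pm1\}^N\to\{\pm1\}$ that depends on at most $t$ coordinates. To learn it is to identify it, with probability at least $2/3$, from examples $(x,f(x))$ with $x$ uniform. The problem goes back to Blum and Langley (1997). Exhaustive search takes time about $N^t$. The algorithms of Mossel, O'Donnell and Servedio (2004) and Valiant (2015) improve the exponent by a constant factor. We assume only that the exponent is unbounded.

**Hypothesis J.** There is no constant $A$ such that, for every $t$, $t$-juntas can be learned in time $O_t(N^A)$.

Vardi (2026) derives hardness for slowly growing $t$ from the subexponential hardness of learning with errors. That result does not cover the fixed values of $t$ used here.

### 3.2. Hidden parities

Fix an integer $t\ge1$ and a rational $\gamma\in(0,1]$. In the problem $\mathsf{Par}(t,\gamma)$, one draws i.i.d. samples from a law on $\{\pm1\}^N$. This law is either uniform, or has density $1+\gamma\chi_S$ with respect to the uniform law for an unknown set $S$ of size $t$. An algorithm *solves* the problem if it tells which case holds with probability at least $2/3$, whatever $S$ may be.

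The next lemma is a version of the reduction from juntas to noisy parities of Feldman, Gopalan, Khot and Ponnuswami (2009).

**Lemma 3.1.** *Under Hypothesis J, for every $A$ there are $t\ge3$ and a rational $\gamma\in(0,1]$ such that $\mathsf{Par}(t,\gamma)$ cannot be solved in time $O_{t,\gamma}(N^A)$.*

*Proof.* Suppose that the conclusion fails for some $A$, which we may take to be at least $3$. For $t\le2$, estimating all correlations solves $\mathsf{Par}(t,\gamma)$ in time $O_\gamma(N^3)$. Thus all these problems can be solved in time $O_{t,\gamma}(N^A)$. A majority vote over $O(\log N)$ runs brings the error probability down to $N^{-2}$.

Let $f$ be a $t$-junta, and let $J$ be its set of relevant coordinates. Fix $i\in[N]$, a set $R\ni i$ and a sign $\sigma$. From an example $(x,f(x))$, form $x'$ by setting $x'_i=\sigma f(x)x_i$, keeping the other coordinates in $R$, and drawing the coordinates outside $R$ afresh. For nonempty $T$,
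$$\mathbb E\,\chi_T(x')=\begin{cases}\sigma\hat f(T),&\text{if } i\in T\subset R,\\0,&\text{otherwise.}\end{cases}$$

If $i\notin J$, all these coefficients vanish and $x'$ is uniform.

If $i\in J$, let $S$ be minimal for inclusion among the sets that contain $i$ and satisfy $\hat f(S)\ne0$. Suppose that $R\cap J=S$ and that $\sigma$ is the sign of $\hat f(S)$. By minimality, $x'$ has density $1+|\hat f(S)|\chi_S$. Moreover, $|\hat f(S)|$ is a multiple of $2^{1-t}$. If $R$ contains each $j\neq i$ independently with probability $1/2$, then $R\cap J=S$ with probability at least $2^{-t}$.

For each $i$, draw $O(2^t\log N)$ such sets $R$. For each of them, run the algorithms for $\mathsf{Par}(t',\gamma)$ on $x'$, with both signs $\sigma$, all $t'\le t$ and all multiples $\gamma\in(0,1]$ of $2^{1-t}$. Declare $i$ relevant if some run reports a parity. There are $O_t(N\log N)$ runs in all, so this recovers $J$ with probability $1-o(1)$. A further $O(t2^t)$ examples give the truth table of $f$ with probability at least $0.9$. The total time is $O_t(N^{A+2})$, which contradicts Hypothesis J. $\square$

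## 4. Amplification of hidden parities

In this section $t\ge3$ and $\gamma$ are fixed, and
$$\kappa=t-\log_2(1+\gamma)\in[t-1,t).$$
In particular, $\kappa\ge2$.

### 4.1. Splitting the rows of a matrix

Let $B\ge1$ be an integer. Draw $B$ independent vectors in $\{\pm1\}^t$ with density $1+\gamma\chi_{[t]}$. Set $\xi_i=1$ if the $i$th coordinate is $+1$ in all $B$ vectors, and $\xi_i=0$ otherwise. Let $\nu_B$ be the law of $\xi\in\{0,1\}^t$. It is invariant under permutations of the coordinates, and it gives the all-ones vector $\mathbf 1$ the mass
$$\nu_B(\mathbf 1)=\big((1+\gamma)2^{-t}\big)^B=2^{-\kappa B}.$$
With $B^+=\lceil\kappa B\rceil$, we can therefore write
$$\nu_B=2^{-B^+}\delta_{\mathbf 1}+\big(1-2^{-B^+}\big)\nu_B^-,\tag{4.1}$$
where $\delta_{\mathbf 1}$ is a point mass and $\nu_B^-$ is a probability measure. To sample $\nu_B^-$, draw from $\nu_B$ and reject the outcome $\mathbf 1$ with probability $2^{\kappa B-B^+}$. This takes at most two trials on average.

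**Definition 4.1.** For $Y\in\{0,1\}^{d\times m}$, the random matrix $\mathsf{Split}_B(Y)\in\{0,1\}^{2td\times m}$ is generated as follows.

1. Choose disjoint sets $I_1,\dots,I_d\subset[2td]$ of size $t$, each uniformly among the rows not yet chosen.
2. For each $j\in[d]$ and each column $h$, set the entries in $I_j\times\{h\}$ to $\mathbf 1$ if $Y_{jh}=1$. If $Y_{jh}=0$, draw them from $\nu_B^-$.
3. Draw all other entries from the Bernoulli law $\mathrm{Ber}(2^{-B})$.

All draws are independent.

For $0\le j\le d$, define a law $P^{B,d}_j$ on $\{0,1\}^{2td\times m}$ as follows. Choose only $I_1,\dots,I_j$. Draw the blocks $I_i\times\{h\}$, for $i\le j$ and $h\in[m]$, independently from $\nu_B$. Draw all other entries independently from $\mathrm{Ber}(2^{-B})$. By (4.1),
$$Y\text{ has i.i.d. }\mathrm{Ber}(2^{-B^+})\text{ entries}\quad\Longrightarrow\quad\mathsf{Split}_B(Y)\sim P^{B,d}_d.\tag{4.2}$$

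Two consecutive laws in this family differ by one hidden parity.

**Lemma 4.1.** *Let $d\ge N$ and $1\le j\le d$. There is a randomized map, running in expected time $O_{t,\gamma}(dmB)$, that turns $mB$ samples of $\mathsf{Par}(t,\gamma)$ into a matrix. The law of this matrix is $P^{B,d}_{j-1}$ if the samples are uniform. It is $P^{B,d}_j$ if they have density $1+\gamma\chi_S$, whatever $S$ may be.*

*Proof.* Generate $I_1,\dots,I_{j-1}$ and their entries as in $P^{B,d}_{j-1}$. The set $F$ of remaining rows has size at least $td\ge N$. Draw a uniform injection $\pi:[N]\to F$. Assign $B$ of the samples to each column $h$. For $i\in[N]$, set the entry $(\pi(i),h)$ to $1$ if coordinate $i$ is $+1$ in all these $B$ samples, and to $0$ otherwise. Fill the other rows of $F$ with independent $\mathrm{Ber}(2^{-B})$ entries.

If the samples are uniform, all entries in the rows $F$ are i.i.d. $\mathrm{Ber}(2^{-B})$. In the other case, $\pi(S)$ is a uniform $t$-subset of $F$. Given $\pi$, the blocks $\pi(S)\times\{h\}$ are independent with law $\nu_B$. The other entries in the rows $F$ are i.i.d. $\mathrm{Ber}(2^{-B})$, and independent of these blocks. Thus $\pi(S)$ plays the role of $I_j$. $\square$

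### 4.2. Repeated splitting

Fix integers $L,B_0,m,N\ge1$, and put
$$B_l=B_{l-1}^+\quad(1\le l\le L),\qquad d_l=(2t)^{L-l}N\quad(0\le l\le L).$$
Since $\kappa\ge2$, we have $B_l+1\le\kappa B_{l-1}+2\le\kappa(B_{l-1}+1)$. Hence
$$B_L\le\kappa^L(B_0+1).\tag{4.3}$$
Let $Y^{(L)}$ be a $d_L\times m$ matrix with i.i.d. $\mathrm{Ber}(2^{-B_L})$ entries, and define
$$Y^{(l-1)}=\mathsf{Split}_{B_{l-1}}\big(Y^{(l)}\big),\qquad l=L,\dots,1.$$
Let $Q_1$ be the law of $Y^{(0)}$. Let $Q_0$ be the law of a $d_0\times m$ matrix with i.i.d. $\mathrm{Ber}(2^{-B_0})$ entries.

**Proposition 4.1.** *The matrix $Y^{(0)}$ has $t^L$ rows that are all equal to $1$ on a common set of columns. The size of this set is binomial with parameters $m$ and $2^{-B_L}$.*

*Proof.* Take the columns in which the first row of $Y^{(L)}$ equals $1$. Each application of $\mathsf{Split}$ replaces a row that equals $1$ on these columns by $t$ rows with the same property, and distinct rows give disjoint sets of rows. $\square$

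Under $Q_0$, a given set of $t^L$ rows is all ones in a fraction $2^{-t^LB_0}$ of the columns. By (4.3), the fraction under $Q_1$ is at least $2^{-\kappa^L(B_0+1)}$ on average. Even so, the two laws are hard to tell apart.

**Proposition 4.2.** *Let $\phi$ be a randomized test that runs in time $T$ and satisfies $\mathbb E_{Q_0}\phi-\mathbb E_{Q_1}\phi\ge\eta>0$. Then $\mathsf{Par}(t,\gamma)$ in dimension $N$ can be solved in time*
$$O_{t,\gamma}\big((d_0/\eta)^2\,(T+d_0mB_L)\big).$$

*Proof.* For $1\le l\le L$ and $0\le j\le d_l$, let $H_{l,j}$ be the law obtained by drawing a matrix from $P^{B_{l-1},d_l}_j$ and applying $\mathsf{Split}_{B_{l-2}},\dots,\mathsf{Split}_{B_0}$ in this order. When $l=1$, nothing is applied.

The law $P^{B_{l-1},d_l}_0$ is that of a $d_{l-1}\times m$ matrix with i.i.d. $\mathrm{Ber}(2^{-B_{l-1}})$ entries. Together with (4.2), this gives
$$H_{1,0}=Q_0,\qquad H_{l,0}=H_{l-1,d_{l-1}}\quad(l\ge2),\qquad H_{L,d_L}=Q_1.$$
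These laws therefore form a chain from $Q_0$ to $Q_1$, with $D=d_1+\dots+d_L\le d_0$ steps.

Consider the following trial. Choose a pair $(l,j)$ with $1\le l\le L$ and $1\le j\le d_l$ uniformly at random. Apply Lemma 4.1, with $B=B_{l-1}$ and $d=d_l\ge N$, to fresh samples. Then apply the remaining splittings, and return the value of $\phi$. The mean of the trial is
$$q_0=\frac1D\sum_{l,j}\mathbb E_{H_{l,j-1}}\phi\qquad\text{or}\qquad q_1=\frac1D\sum_{l,j}\mathbb E_{H_{l,j}}\phi,$$
according as the samples are uniform or contain a parity. Neither number depends on $S$, and the sums telescope:
$$q_0-q_1=\big(\mathbb E_{Q_0}\phi-\mathbb E_{Q_1}\phi\big)/D\ge\eta/d_0 .$$

Run $M=\lceil32d_0^2/\eta^2\rceil$ independent trials on the input, and $M$ more on simulated uniform samples. Let $\hat q$ and $\hat q_0$ be the two averages. By Hoeffding's inequality, both are at distance less than $\eta/(4d_0)$ from their means, except with probability $4e^{-4}<0.08$. Report a parity if $\hat q_0-\hat q\ge\eta/(2d_0)$.

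Each trial takes expected time $O_{t,\gamma}(T+d_0mB_L)$. Stopping at ten times the bound on the expected total time adds at most $0.1$ to the error probability. $\square$

The later splittings treat all rows alike and need not know which rows are planted. This allows a single parity problem, with fixed $t$, to serve at every level.

## 5. Complexity theoretic lower bounds

### 5.1. Reduction to Gaussian samples

We place the binary matrix in an off-diagonal block of $\hat\Sigma$.

**Lemma 5.1.** *Let $B\ge6$, $d\le\min(\sqrt n,p/2)$ and $m=\lfloor p/2\rfloor$. There is a randomized map from $Y\in\{0,1\}^{d\times m}$ to $X\in\mathbf R^{n\times p}$, running in time $O(np^2)$, with the following properties.*

(i) *If $Y$ has i.i.d. $\mathrm{Ber}(2^{-B})$ entries, then $X$ follows $H_0$.*

(ii) *Suppose that $Y$ has a $K\times k'$ submatrix of ones, with $K+k'\le k$, and that $s=\sqrt{BKk'/3}\ge6$. Then, with probability at least $1-2e^{-s^2/128}$,*
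$$\lambda^k_{\max}(\hat\Sigma)\ge1+\frac{s}{2\sqrt n}.$$

*Proof.* Let $z$ be the upper $2^{-B}$-quantile of $\mathcal N(0,1)$. By Lemma A.2, $z^2\ge B/3$. Independently for each $(i,h)$, draw $W_{ih}$ from $\mathcal N(0,1)$ conditioned on $W_{ih}>z$ if $Y_{ih}=1$, and on $W_{ih}\le z$ otherwise.

Draw independent standard Gaussian matrices $G\in\mathbf R^{n\times d}$, $Z\in\mathbf R^{n\times m}$ and $G'\in\mathbf R^{n\times(p-d-m)}$. Write $G=UR$, where $U$ has orthonormal columns and $R$ is upper triangular with positive diagonal. Set
$$X=\big[\;G\;\big|\;UW+(I_n-UU^\top)Z\;\big|\;G'\;\big].$$

In case (i), $W$ is a standard Gaussian matrix. Given $G$, so is the middle block of $X$. This proves (i).

In case (ii), let $u\in\mathbf R^d$ and $w\in\mathbf R^m$ be the indicators of the rows and of the columns of the submatrix, normalized to unit length. Then
$$u^\top Ww\ge z\sqrt{Kk'}\ge s.$$
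The vector $v=(u,w,0)/\sqrt2$ belongs to $\mathcal B_0(k)$, and
$$2|Xv|^2=|Ru+Ww|^2+|(I_n-UU^\top)Zw|^2,\qquad|Ru+Ww|\ge u^\top Ru+s.$$

Put $x=s/8$. By Lemma A.1(b), $u^\top Ru$ has the law of
$$\sum_iu_i^2|g_i|+\sum_{i<j}u_iu_jg_{ij},$$
where the vectors $g_i\in\mathbf R^{n-i+1}$ and the scalars $g_{ij}$ are independent and standard Gaussian. This expression is a $1$-Lipschitz function of them, because $\sum_iu_i^4+\sum_{i<j}u_i^2u_j^2\le1$. Its mean is at least $\sqrt{n-d}\ge\sqrt n-1$. By Gaussian concentration,
$$u^\top Ru\ge\sqrt n-1-x,$$
except with probability $e^{-x^2/2}$.

Next, $|(I_n-UU^\top)Zw|^2$ has law $\chi^2_{n-d}$. By Lemma A.1(a), it is at least $n-\sqrt n-2x\sqrt n$, except with probability $e^{-x^2}$.

Since $s-1-x\ge0$, these two bounds give
$$2|Xv|^2\ge n+2(s-1-x)\sqrt n+n-(1+2x)\sqrt n=2n+\Big(\frac{3s}2-3\Big)\sqrt n\ge2n+s\sqrt n .$$
Dividing by $2n$ proves (ii). $\square$

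### 5.2. Lower bounds for all relaxations

**Theorem 5.1.** *For every $a\in(0,1)$ and $b\ge1$, there is a constant $A=A(a,b)$ with the following property. Let $t\ge3$, let $\gamma\in(0,1]$ be rational, and set*
$$c_*=\frac12\Big(1-\frac{\log\kappa}{\log t}\Big)>0,\qquad\kappa=t-\log_2(1+\gamma).$$
*There is $c_0=c_0(a,t,\gamma)>0$ such that, if an algorithm with running time $p^b$ certifies*
$$\lambda^k_{\max}\le1+c_0\,r^{c_*}\sqrt{\frac{k\log p}n}$$
*for some $n$ and $k$ satisfying (2.2), then $\mathsf{Par}(t,\gamma)$ can be solved in time $O_{t,\gamma}(N^A)$.*

*Proof.* Let $\psi$ be the algorithm. We may assume that $N$ is large, since exhaustive search handles bounded $N$. Take $p=\lceil N^{4/a}\rceil$, $m=\lfloor p/2\rfloor$ and $\ell=(a/14)\log_2p$.

*Choice of the depth.* Let $L$ be the largest integer such that $t^L\le\min(k/2,\ell)$, and put $K=t^L$. For large $N$, we have $L\ge1$ and
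$$K\ge\frac{ar}{14t}.$$
Define $B_0=\lfloor7\ell/\kappa^L\rfloor-1$. Since $\kappa^L\le K\le\ell$, we have $B_0\ge6$ and $B_0\ge5\ell/\kappa^L$. By (4.3),
$$B_L\le7\ell=\frac a2\log_2p.$$
Moreover, $d_0=(2t)^LN\le K^2N\le\ell^2N$. As $\sqrt n\ge N^2$ and $p\ge N^4$, we get $d_0\le\min(\sqrt n,p/2)$ for large $N$. Lemma 5.1 thus applies with $B=B_0$ and $d=d_0$.

*The planted eigenvalue.* Draw $Y$ from $Q_1$. The number of columns in Proposition 4.1 has mean at least $mp^{-a/2}\ge p^{1-a/2}/3$, which exceeds $2k$ for large $p$. By the Chernoff bound, there are at least $k$ such columns, except with probability $e^{-\sqrt p/24}$.

On this event, $Y$ has a $K\times k'$ submatrix of ones with $k'=\lfloor k/2\rfloor\ge k/3$, and $K+k'\le k$. Since $(t/\kappa)^L=K^{2c_*}$, the quantity $s$ of Lemma 5.1 satisfies
$$s^2=\frac{B_0Kk'}3\ge\frac59\,\ell k\Big(\frac t\kappa\Big)^L=\frac59\,\ell kK^{2c_*}\ge c_1^2\,r^{2c_*}k\log p,$$
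with $c_1=c_1(a,t,\gamma)>0$. In particular, $s^2/\log p\to\infty$.

Take $c_0=c_1/4$. For large $p$, the matrix $X$ produced from $Y$ then violates the bound in the theorem, with probability at least
$$1-e^{-\sqrt p/24}-2e^{-s^2/128}\ge1-\delta/2.$$

*The test.* Let $\phi(Y)=\psi(X)$, and let $\beta$ be the supremum in Definition 2.1. The previous step gives $\mathbb E_{Q_1}\phi\le\beta+\delta/2$. Lemma 5.1(i) gives $\mathbb E_{Q_0}\phi\ge\beta+\delta$. Proposition 4.2 applies with $\eta=\delta/2$ and $T=O(p^b+np^2)$. It solves $\mathsf{Par}(t,\gamma)$ in time
$$O_{t,\gamma}\big(p^{2+2/a}(p^b+p^{3+1/a})\big).$$
As $p=\lceil N^{4/a}\rceil$, this is $O_{t,\gamma}(N^A)$ with $A=(4/a)(b+5+3/a)$. $\square$

**Corollary 5.1.** *Assume Hypothesis J. For every $a\in(0,1)$ and $b\ge1$, there is $c>0$ such that, for all $n$ and $k$ satisfying (2.2), no algorithm with running time $p^b$ certifies*
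$$\lambda^k_{\max}\le1+\min(k,\log p)^c\sqrt{\frac{k\log p}n}.$$
*In particular, no polynomial-time relaxation satisfies $(B_1)$, whatever the constant $C$. When $k\le\log p$, no relaxation computable in time $p^b$ satisfies $(B_\alpha)$ for any $\alpha<1+2c$.*

*Proof.* Take $A$ from Theorem 5.1, and then $(t,\gamma)$ from Lemma 3.1. Let $0<c<c_*$. Since $r\to\infty$, we have $r^c\le c_0r^{c_*}$ for large $p$. An algorithm that certifies a bound also certifies every larger bound, so Theorem 5.1 gives a contradiction. The last two claims follow because $C\le r^c$ for large $p$, and because $Ck^{(\alpha-1)/2}\le k^c$ for large $k$ when $\alpha<1+2c$. $\square$

The exponent can be made explicit under the usual stronger conjecture that $\mathsf{Par}(t,1/2)$ requires time $N^{\Omega(t)}$. One may then take $t=O_a(b)$, so that $c$ is of order $1/(b\log b)$ for large $b$.

The depth $L$ is limited by $B_L\lesssim\log p$, since the first row of $Y^{(L)}$ must contain some ones. This is why the gap is a power of $\min(k,\log p)$ and not of $k$. The law $Q_1$ also contains many smaller hidden blocks. They do not help a certifier, which must reject every input with a large sparse eigenvalue. They do prevent the same argument from applying to tests that are only required to work in the spiked model.

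## 6. Generalization to non-Gaussian entries

Rotational invariance was used only in Lemma 5.1. When $n$ is close to $k\log p$, this step can be bypassed.

Let $\mu$ be a law on $\mathbf R$ with mean zero and variance one. Choose $z>0$ and an integer $B_0\ge1$ such that $\mu([z,\infty))\ge2^{-B_0}$. Write
$$\mu=2^{-B_0}\mu_1+(1-2^{-B_0})\mu_0,$$
where $\mu_1$ is $\mu$ conditioned on $[z,\infty)$. We assume that $\mu_0$ and $\mu_1$ can be sampled at unit cost. In this section, $H_0$ states that the entries of $X$ are i.i.d. with law $\mu$.

**Theorem 6.1.** *Assume Hypothesis J. For every $a\in(0,1)$ and $b\ge1$, there is $c>0$ such that, for all such $\mu$ and all $n$ and $k$ satisfying (2.2), no algorithm with running time $p^b$ certifies*
$$\lambda^k_{\max}\le\frac kn(\log p)^{1+c}.$$

*Proof.* Take $A$ and $(t,\gamma)$ as in the proof of Corollary 5.1. Let $p=\lceil N^{4/a}\rceil$ and $m=p$. Let $L$ be the largest integer such that $\kappa^L(B_0+1)\le(a/2)\log_2p$. Then $K=t^L$ is of order $(\log p)^{\log t/\log\kappa}$, and $d_0\le K^2N\le n$ for large $N$.

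Given $Y\in\{0,1\}^{d_0\times p}$, draw $X_{ih}$ from $\mu_{Y_{ih}}$ for $i\le d_0$. Draw the remaining rows of $X$ from $\mu$. If $Y\sim Q_0$, then $X$ follows $H_0$.

If $Y\sim Q_1$, Proposition 4.1 and the Chernoff bound give a $K\times k$ submatrix of $X$ whose entries are all at least $z$, except with probability $e^{-\sqrt p/8}$. The normalized indicator $w$ of its columns satisfies $|Xw|^2\ge z^2Kk$. Hence
$$\lambda^k_{\max}(\hat\Sigma)\ge z^2Kk/n.$$
For $0<c<\log t/\log\kappa-1$ and large $p$, this exceeds the bound in the theorem. Proposition 4.2 now solves $\mathsf{Par}(t,\gamma)$ in time $O_{t,\gamma}(N^A)$, exactly as before. This contradicts the choice of $(t,\gamma)$. $\square$

A matrix $\Phi$ has the *restricted isometry property* of order $k$ and constant $\varepsilon\in(0,1)$ if $\big||\Phi v|^2-1\big|\le\varepsilon$ for all $v\in\mathcal B_0(k)$. For sub-Gaussian $\mu$, the matrix $X/\sqrt n$ has this property with high probability once $n\ge Ck\log p$, with $C$ depending on $\mu$ and $\varepsilon$.

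**Corollary 6.1.** *Assume Hypothesis J and (2.2), and let $n\le k(\log p)^{1+o(1)}$. No polynomial-time algorithm accepts only matrices with the restricted isometry property of order $k$ and constant $\varepsilon$, while accepting $X/\sqrt n$ with probability at least $\delta$.*

*Proof.* Such an algorithm certifies $\lambda^k_{\max}\le2$. For every $c>0$ and all large $p$, we have $2\le(k/n)(\log p)^{1+c}$. This contradicts Theorem 6.1. $\square$

## Appendix: Technical lemmas

The first lemma collects standard facts.

**Lemma A.1.**

(a) [Laurent and Massart (2000), Lemma 1] *For $x>0$, $\mathbf P\big(\chi^2_q\le q-2x\sqrt q\big)\le e^{-x^2}$.*

(b) [Bartlett decomposition; see Muirhead (1982)] *Let $G=UR$ be the factorization of an $n\times d$ standard Gaussian matrix, $d\le n$, with $U^\top U=I_d$ and $R$ upper triangular with positive diagonal. The entries $R_{ij}$, $i\le j$, are independent, with $R_{ii}^2\sim\chi^2_{n-i+1}$ and $R_{ij}\sim\mathcal N(0,1)$ for $i<j$. Moreover, $\mathbb ER_{ii}\ge\sqrt{n-i}$, because the Gaussian Poincaré inequality gives $\operatorname{Var}R_{ii}\le1$.*

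(c) [Davidson and Szarek (2001)] *The largest singular value of an $n\times k$ standard Gaussian matrix exceeds $\sqrt n+\sqrt k+x$ with probability at most $e^{-x^2/2}$.*

**Lemma A.2.** *If $B\ge6$ and $\mathbf P(\mathcal N(0,1)>z)=2^{-B}$, then $z>0$ and $z^2\ge B/3$.*

*Proof.* We have $z>0$ because $2^{-B}<1/2$. Integrating the density over $[z,z+1]$ gives
$$2^{-B}\ge(2\pi)^{-1/2}e^{-(z+1)^2/2}\ge e^{-z^2-2}.$$
Thus $z^2\ge B\log2-2$, which is at least $B/3$ when $B\ge6$. $\square$

## References

Applebaum, B., Barak, B. and Wigderson, A. (2010). Public-key cryptography from different assumptions. *STOC*.

Bandeira, A. S., Kunisky, D. and Wein, A. S. (2020). Computational hardness of certifying bounds on constrained PCA problems. *ITCS*.

Berthet, Q. and Rigollet, P. (2013a). Optimal detection of sparse principal components in high dimension. *Ann. Statist.* **41** 1780–1815.

Berthet, Q. and Rigollet, P. (2013b). Complexity theoretic lower bounds for sparse principal component detection. *COLT*.

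Blum, A. and Langley, P. (1997). Selection of relevant features and examples in machine learning. *Artificial Intelligence* **97** 245–271.

Brennan, M. and Bresler, G. (2019). Optimal average-case reductions to sparse PCA: universality and strong hardness. *COLT*.

Chan, S. O., Papailiopoulos, D. and Rubinstein, A. (2016). On the approximability of sparse PCA. *COLT*.

Davidson, K. R. and Szarek, S. J. (2001). Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces* **I**.

Ding, Y., Kunisky, D., Wein, A. S. and Bandeira, A. S. (2021). The average-case time complexity of certifying the restricted isometry property. arXiv:2005.11270.

Elias, P. (1954). Error-free coding. *IRE Trans. Inform. Theory* **4** 29–37.

Feldman, V., Gopalan, P., Khot, S. and Ponnuswami, A. K. (2009). On agnostic learning of parities, monomials, and halfspaces. *SIAM J. Comput.* **39** 606–645.

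Gao, C., Ma, Z. and Zhou, H. H. (2017). Sparse CCA: adaptive estimation and computational barriers. *Ann. Statist.* **45** 2074–2101.

Goldreich, O., Goldwasser, S. and Micali, S. (1986). How to construct random functions. *J. ACM* **33** 792–807.

Koiran, P. and Zouzias, A. (2014). Hidden cliques and the certification of the restricted isometry property. arXiv:1211.0665.

Laurent, B. and Massart, P. (2000). Adaptive estimation of a quadratic functional by model selection. *Ann. Statist.* **28** 1302–1338.

Ma, Z. and Wu, Y. (2015). Computational barriers in minimax submatrix detection. *Ann. Statist.* **43** 1089–1116.

Mossel, E., O'Donnell, R. and Servedio, R. A. (2004). Learning functions of $k$ relevant variables. *J. Comput. System Sci.* **69** 421–434.

Muirhead, R. J. (1982). *Aspects of Multivariate Statistical Theory*. Wiley.

Natarajan, A. and Wu, Y. (2014). Computational complexity of certifying restricted isometry property. arXiv:1406.5791.

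Tang, R., Han, Y. and Zhang, A. R. (2026). From reverse detection–estimation gaps to computational lower bounds for norm approximation. arXiv:2604.00966.

Valiant, G. (2015). Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem. *J. ACM* **62**.

Vardi, G. (2026). Hardness of learning juntas and decision trees from subexponential LWE. arXiv:2611.41514.

Wang, T., Berthet, Q. and Plan, Y. (2016). Average-case hardness of RIP certification. arXiv:1605.09646.

Weed, J. (2018). Approximately certifying the restricted isometry property is hard. arXiv:1704.00468.
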